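\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\renewcommand{\qedsymbol}{Q.E.D.}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}

\title{Ruelle zeta function and acyclic flat vector bundles:\\
zeros and poles at the origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that Fried's formula for the Ruelle zeta function at zero does
not extend to acyclic unimodular flat vector bundles, even in constant
curvature. On infinitely many closed hyperbolic $3$-manifolds, such bundles
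realize every even order at zero and every nonzero ratio of the leading
coefficient to the torsion. We then show that in variable negative curvature
the zeta function of an acyclic unitary character can have a zero, a pole, or
any real value at the origin. This disproves the regularity assertion of the
Fried conjecture, which the counterexample of Becker-Lawton leaves open.

\medskip
{\bf Keywords} flat vector bundle, Ruelle zeta function, analytic torsion

{\bf 2020 MR Subject Classification} 58J52, 37C30
\end{abstract}

\section{Introduction}

Let $(\Sigma,g)$ be a closed oriented negatively curved $3$-manifold and $\rho$
a finite dimensional representation of $\pi_1(\Sigma)$. The Ruelle zeta
function is the meromorphic continuation of the product
$$R_{g,\rho}(s)=\prod_o\det\left(1-\rho(o)e^{-sl(o)}\right)$$
over the oriented primitive closed geodesics $o$, of length $l(o)$. Fried
\cite{F1} proved that if $g$ is hyperbolic and $\rho$ is acyclic and unitary,
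then $R_{g,\rho}$ has neither a zero nor a pole at $0$, and $R_{g,\rho}(0)$ is
the square of the Ray-Singer torsion. He later proposed two extensions.

The first is to non-unitary representations \cite[pp.~62--66]{F2}. Fried
suggested that acyclicity and $|\det\rho|=1$ might suffice for the formula to
hold in absolute value. For hyperbolic metrics this is known for
representations coming from the isometry group (Wotzke \cite{W}, Shen
\cite{Sh}) and for those close to an acyclic unitary one (Spilioti \cite{S1},
M\"uller \cite{M2}). For general $\rho$, M\"uller expressed the leading term
through the generalized kernel of a non-self-adjoint Laplacian. His formula does
not decide whether acyclicity forces regularity at zero (cf.\ the survey
\cite[\S1.2]{S2}).

The second is to unitary representations and analytic metrics of variable
curvature \cite[p.~181]{F3}. Dang-Guillarmou-Rivi\`ere-Shen \cite{DGRS} proved it
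in a neighborhood of the hyperbolic metric which depends on $\rho$. Recently,
Becker-Lawton \cite{BL} showed that the formula for the value can fail. Their
zeta functions are holomorphic at zero, and they do not determine whether these
vanish there. To our knowledge, no acyclic example with a zero or a pole was
known in either setting.

The first aim of this article is to answer the question on non-unitary
representations in the negative. On infinitely many hyperbolic $3$-manifolds,
acyclic representations into ${\rm SL}_N(\C)$ realize every even order at zero,
and every nonzero ratio of the leading coefficient to the torsion
(Theorem~\ref{A}). Odd orders are excluded by \cite{M2}.

The method comes from Ma-Zhang \cite{MZ}. They study the non-self-adjoint
signature operator by placing its connection in a complex family whose real
members are unitary, continuing identities analytically from the real members,
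and treating the torsion as a holomorphic function. We do this for Fried's
formula. It continues as an identity of meromorphic functions of the
connection, and our examples are points of indeterminacy of $R_{g,\rho}(s)$ as
a function of $(s,\rho)$.

Our second aim is to show that regularity fails for unitary representations too.
For a fixed acyclic character of finite order and analytic metrics near a
hyperbolic one, we obtain a zero, a pole, and every real value at the origin
(Theorem~\ref{B}). This part builds on \cite{BL} and on
Ceki\'c-Delarue-Dyatlov-Paternain \cite{CDDP}.

\section{Signature operator and the Ruelle zeta function in constant curvature}

In this section $g$ is hyperbolic and we write $R_\rho=R_{g,\rho}$. All
manifolds are connected, and $\av$ denotes the mean value of a function.

For acyclic $\rho$, let $\tau(\rho)\in\C^*$ be the Reidemeister torsion, taken
without absolute values. Let $\rho^\vee$ be the dual representation. Using the
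same oriented lifts of cells for both, set
\begin{equation}
\cT(\rho)=\tau(\rho)\tau(\rho^\vee).
\end{equation}
Then $\cT$ is independent of the choices, holomorphic in $\rho$, and
multiplicative under direct sums. If $|\det\rho|=1$, then
$|\cT(\rho)|=|\tau(\rho)|^2$ by Poincar\'e duality, and this is the square of
the Ray-Singer torsion \cite{M1}. Between $\tau$ and $\tau^{-1}$ we take the
convention in which the theorem of \cite{F1} (cf.\ \cite[\S1]{M2}) reads
\begin{equation}\label{fried}
R_\rho(0)=\cT(\rho)\quad\text{for $\rho$ acyclic and unitary}.
\end{equation}

\subsection{A class of hyperbolic $3$-manifolds}

Let $r\in\{1,2\}$. We say that a closed oriented hyperbolic $3$-manifold
$\Sigma$ is \emph{of type $r$} if it carries real closed $1$-forms
$\eta_0,\dots,\eta_r$ giving a basis of $H^1(\Sigma,\R)$, and real $1$-forms
$\nu_1,\dots,\nu_r$, such that
\begin{equation}\label{type}
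\eta_j\wedge\eta_k=0,\qquad \eta_0\wedge\eta_j=d\nu_j\qquad(1\le j,k\le r),
\end{equation}
and such that the symmetric matrix
$\ell_{jk}={\rm vol}(\Sigma)^{-1}\int_\Sigma\nu_j\wedge d\nu_k$ is
nondegenerate, and indefinite if $r=2$.

\begin{prop}\label{exist}
For $r=1,2$ there are infinitely many manifolds of type $r$.
\end{prop}

\begin{proof}
Take a closed oriented surface of genus $r$ with a standard symplectic system of
simple curves $c_j,c_j'$. Let $Y$ be the mapping torus of the Dehn twist along
$c_1$, composed when $r=2$ with the inverse twist along $c_2$. Let $\eta_0$ be a
Thom form of a fibre. Let $\eta_j$, $j\ge1$, be Thom forms, with disjoint
supports, of the tori swept out by the $c_j$. By the Wang sequence these forms
give a basis of $H^1(Y,\R)$.

The form $\eta_0\wedge\eta_j$ is dual to $c_j$. The annulus swept out by $c_j'$,
together with a chain in the fibre, has boundary $\pm c_j$, the sign being that
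of the twist. It meets a copy of $c_k$ in another fibre $\delta_{jk}$ times.
Hence (\ref{type}) holds on $Y$, and the linking matrix
$\int_Y\nu_j\wedge\eta_0\wedge\eta_k$ is $\pm1$ or $\pm{\rm diag}(1,-1)$. Here
moving the fibre changes $\eta_0$ by an exact form, which does not affect the
integral since $d\nu_j\wedge\eta_k=0$.

By Myers \cite{My}, $Y$ contains a null-homotopic knot whose complement
$\Sigma_\infty$ is hyperbolic of finite volume. Let $\Sigma_n$ be obtained by
$1/n$ surgery, so that $b_1(\Sigma_n)=b_1(Y)$. By Thurston \cite{Th}, the
$\Sigma_n$ are hyperbolic for large $n$, include infinitely many distinct
manifolds, and converge geometrically to $\Sigma_\infty$. A manifold obtained by
surgery on a null-homotopic knot in $Y$ has a degree one map to $Y$
\cite[\S3]{BW}. This map is injective on real cohomology, and we pull back the
forms.
\end{proof}

Let $\omega_j$ be the harmonic representative of $\eta_j$. We may change
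$\eta_1,\dots,\eta_r$ linearly, add a combination of them to $\eta_0$, and
rescale $\eta_0$. So we assume that
\begin{equation}
\av\langle\omega_j,\omega_k\rangle=\delta_{jk},\qquad
\ell_{jk}=\ell_j\delta_{jk}.
\end{equation}
The $\ell_j$ are real, nonzero and distinct. If $r=1$, then $\omega_0$ can be
any real harmonic form with $\av|\omega_0|^2=1$.

\subsection{Analytic continuation of Fried's formula}

Let $\Sigma$ be of type $r$. Let $A=(A_1,\dots,A_r)$ range over a ball in
$M_N(\C)^r$ centered at $0$, of any fixed radius. By (\ref{type}), the
connection
\begin{equation}
d_t=d+t\Theta,\qquad\Theta=\eta_0+\sum_{j=1}^rA_j\eta_j,\qquad t\in\C,
\end{equation}
on $\Sigma\times\C^N$ is flat. Let $\rho_{t,A}$ be its holonomy. It is unitary
if $t\in i\R$ and the $A_j$ are Hermitian.

Set $\delta_t=(-1)^k*d_t*$ and $\Delta^k=d_t\delta_t+\delta_td_t$ on $k$-forms.
This is the square of the odd signature operator, and in general it is not
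self-adjoint. In dimension three the determinant formula of
\cite[Theorem~1]{S1}, \cite{M2} states that, for a constant $c_N$,
\begin{equation}\label{det}
R_{\rho_{t,A}}(s)=e^{c_Ns}\,
\frac{\det(\Delta^0+s^2+2s)\det(\Delta^0+s^2)\det(\Delta^0+s^2-2s)}
{\det(\Delta^1+s^2)} .
\end{equation}

\begin{prop}\label{model}
For small $t\ne0$ the representation $\rho=\rho_{t,A}$ is acyclic, and near
$z=0$,
\begin{equation}\label{local}
R_\rho(t^2z)=\cT(\rho)\,(1+O(z))\,
\frac{q(2z-t^2z^2)\,q(-2z-t^2z^2)}{p(iz)\,p(-iz)}.
\end{equation}
Here $q$ is a monic polynomial of degree $N$, $p$ is a polynomial of degree
$rN$, and $p(0)=q(0)$. Their coefficients are holomorphic in $(t,A)$, including
at $t=0$, where
\begin{equation}\label{pq}
q(z)=\det\Big(z+1+\sum_jA_j^2\Big),\quad
p(z)=\prod_j\Big(1-\frac z{\ell_j}\Big)^N
\det\Big(1+\sum_j\frac{A_j^2}{1-z/\ell_j}\Big).
\end{equation}
\end{prop}

\begin{proof}
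Let $\Pi$ be the spectral projection of $\Delta^k$ for a small fixed disc about
$0$, and $E^k$ its range. It is holomorphic in $(t,A)$, commutes with $d_t$ and
$*$, and is the harmonic projection at $t=0$. The complex $(E^\bullet,d_t)$
computes the cohomology. With $C=*d_t$, it is isomorphic to
\begin{equation}\label{small}
0\to E^0\xrightarrow{\ d_t\ }E^1\xrightarrow{\ C\ }E^1
\xrightarrow{\ \delta_t\ }E^0\to0.
\end{equation}

We trivialize $E^0$ by $v\mapsto\Pi v$, $v\in\C^N$. For
$u=(u_0,\dots,u_r)\in(\C^N)^{r+1}$ put
$$w_j=u_j-A_ju_0,\qquad
\tilde u=\sum_{j=0}^r\eta_ju_j-t\sum_{j=1}^r\nu_jw_j,$$
and trivialize $E^1$ by $u\mapsto\Pi\tilde u$. One has
$d_t\Pi v=t\Pi(\Theta v)$ and
$\delta_t\Pi(\omega_ju_j)=-t\Pi(\langle\Theta,\omega_j\rangle u_j)$. Thus
$d'=t^{-1}d_t$ and $\delta'=t^{-1}\delta_t$ extend holomorphically to $t=0$,
where
\begin{equation}\label{dd}
d'v=(v,A_1v,\dots,A_rv),\qquad \delta'u=-u_0-\sum_jA_ju_j.
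\end{equation}
By (\ref{type}), $d_t\tilde u=-t^2\Theta\wedge\sum_j\nu_jw_j$, and this $2$-form
is $d$-closed. Its harmonic part can therefore be found by pairing with the
$\eta_k$ in place of the $\omega_k$. It follows that $C'=t^{-2}C$ extends to
$t=0$, where
\begin{equation}\label{CC}
C'u=\Big(-\sum_j\ell_jA_jw_j,\ \ell_1w_1,\ \dots,\ \ell_rw_r\Big).
\end{equation}
By (\ref{dd}) and (\ref{CC}), the complex formed by $d',C',\delta'$ is exact at
$t=0$, hence for all small $t$. So (\ref{small}) is exact for small $t\neq0$.

Let $\bar C$ be the operator induced by $C'$ on $E^1/{\rm im}\,d'$, and set
$$q(z)=\det(z-\delta'd'),\qquad\tilde p(z)=\det(\bar C-z).$$
Since $C'$ maps $E^1/{\rm im}\,d'$ isomorphically onto $\ker\delta'$, both
$\tilde p(0)$ and $q(0)$ equal, up to nowhere zero factors, the determinant of
${\rm im}\,d'\oplus\ker\delta'\to E^1$. Hence $\tilde p(0)=\kappa q(0)$ with
$\kappa(t,A)$ holomorphic and nowhere zero. Put $p=\tilde p/\kappa$. At $t=0$
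the $w_j$ are coordinates on the quotient, and
$(\bar Cw)_k=\ell_kw_k+A_k\sum_j\ell_jA_jw_j$. The identity
$\det(D+xy)=\det D\det(1+yD^{-1}x)$ now gives $\kappa=\prod_j\ell_j^N$ at
$t=0$, and (\ref{pq}).

The operator $\Delta^1$ is conjugate to $\Delta^0|_{E^0}=t^2\delta'd'$ on
${\rm im}\,d'$, and induces $t^4\bar C^2$ on the quotient. The regularized
determinants on $\ker\Pi$ are holomorphic and nonzero for small $s$. So
(\ref{det}) becomes
\begin{equation}\label{factor}
R_\rho(s)=W(s,t,A)\,
\frac{\det(t^2\delta'd'+s^2+2s)\det(t^2\delta'd'+s^2-2s)}
{\det(t^4\bar C^2+s^2)},
\end{equation}
with $W$ holomorphic and nowhere zero. This is (\ref{local}) with
$t^{4N(1-r)}\kappa^{-2}W(0,t,A)$ in place of $\cT(\rho)$.

If $t\in i\R\setminus\{0\}$ and the $A_j$ are Hermitian, then $q(0)\neq0$ by
Hodge theory, and the two factors agree by (\ref{fried}). These parameters form
a totally real submanifold of maximal dimension. Both factors are holomorphic
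on the connected set $t\ne0$, so they agree everywhere.
\end{proof}

\subsection{Leading term of the zeta function at zero}

\begin{thm}\label{A}
Let $\Sigma$ be of type $2$. For every $m\in{\bf Z}$ and $c\in\C^*$ there exist
$N$ and acyclic representations $\rho:\pi_1(\Sigma)\to{\rm SL}_N(\C)$,
arbitrarily close to the trivial one, such that
\begin{equation}
R_\rho(s)=c\,\cT(\rho)\,s^{2m}\,(1+O(s)).
\end{equation}
\end{thm}

\begin{proof}
Put $S_0=1+A_1^2+A_2^2$ and $S_1=A_1^2/\ell_1+A_2^2/\ell_2$. As
$\ell_1\neq\ell_2$, the map $(A_1^2,A_2^2)\mapsto(S_0,S_1)$ is an affine
isomorphism. The last determinant in (\ref{pq}) is $\det(S_0+zS_1+O(z^2))$.

First let $N=1$ and $h\in\C$. At $t=0$ the equations
$$q(0)=0,\qquad p'(0)=h$$
are equivalent to $S_0=0$, $S_1=h$. They have a nonempty finite set of solutions
$A\in\C^2$. An isolated zero of a holomorphic map $\C^2\to\C^2$ persists under
perturbation, so there is a nearby solution for all small $t$. For it, $q(z)=z$
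and $p(z)=hz+h'z^2$ with $h'\neq0$. By (\ref{local}), $R_\rho$ has a double pole
at $0$ if $h=0$, while
\begin{equation}\label{value}
R_\rho(0)=-4h^{-2}\,\cT(\rho)\quad\text{if }h\neq0.
\end{equation}

Next let $N=2$. Take
$S_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and a generic
$S_1$, so that $(S_1)_{21}\ne0$ and the corresponding matrices $A_j^2$ are
invertible. Choose square roots $A_j$ at which squaring is locally
biholomorphic. At $t=0$, the map $A\mapsto(q(0),q'(0))=(\det S_0,\tr S_0)$
vanishes and is a submersion at this point, and $p'(0)=-(S_1)_{21}\neq0$. Hence
for all small $t$ there is a nearby $A$ with $q(z)=z^2$, $p(0)=0$ and
$p'(0)\ne0$. By (\ref{local}), $R_\rho$ has a double zero at $0$.

Each of these representations can be made unimodular. Indeed, for any
$y\in\C^2$,
$$(\det\rho_{t,A})^{-1}=\rho_{t',x+y}\otimes\rho_{t',x-y},\qquad
t'=-Nt/2,\quad x_j=\tr A_j/N.$$
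Choose $y$ so that $1+\sum_j(x_j\pm y_j)^2\ne0$ in the limit $t\to0$. By
Proposition \ref{model}, both characters on the right are then acyclic with
$R(0)=\cT$. Adding them to $\rho_{t,A}$ as direct summands changes neither the
order nor the leading coefficient of $R_\rho/\cT(\rho)$.

Finally, $R_\rho/\cT(\rho)$ is multiplicative. We take $|m|$ copies of the
example with a double zero or a double pole, and then adjust the coefficient by
one summand as in (\ref{value}).
\end{proof}

\begin{Rem}
The order is even for every representation \cite[Theorem~1.1]{M2}, so no other
orders are possible. That $\Delta^0$ may have a kernel for acyclic $\rho$ was
known for even symmetric powers of the holonomy of $\Sigma$
(cf.\ \cite[\S1]{M2}), but Fried's formula does hold for those. The positive
results of \cite{S1,M2} do not reach our examples, because the trivial
representation is not acyclic.
\end{Rem}

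\section{Unitary characters and the Ruelle zeta function in variable curvature}

We now take $\Sigma$ of type $1$, so that $b_1(\Sigma)=2$, and deform its
hyperbolic metric $g$ to $e^{2a}g$. As in \cite{BL}, the connection is
$d+it\xi$ with $t$ real and $\xi$ harmonic, and $a$ has size $t^2$. We first
construct four independent linear functionals of $a$. We then show that they
control four coefficients of the zeta function at the origin. From now on
$\Delta\geq0$ is the untwisted Laplacian on functions, and harmonic forms are
real.

\subsection{Products of harmonic $1$-forms}

Let $\mathcal W$ be the span of $1$ and of the functions
$\langle\xi,\xi'\rangle$, for $\xi,\xi'$ harmonic $1$-forms.

\begin{prop}\label{prod}
For infinitely many manifolds of type $1$, one has $\dim\mathcal W=4$ and
$\Delta\mathcal W\not\subset\mathcal W$.
\end{prop}

\begin{proof}
We use the $\Sigma_n$ of Proposition \ref{exist}. Represent a basis of
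$H^1(Y,\R)$ by closed forms vanishing near the knot. They define bases of
$H^1(\Sigma_n,\R)$ whose harmonic representatives have bounded $L^2$ norms. Along
a subsequence, these converge in $C^\infty_{\rm loc}$ to closed and coclosed
$L^2$ forms on $\Sigma_\infty$ with the same periods. The limits are thus
independent, and exact in the cusp. The conditions $\dim\mathcal W=4$ and
$\dim(\mathcal W+\Delta\mathcal W)\ge5$ are open, so it suffices to check them
for the limits.

In the cusp, with metric $y^{-2}(dx^2+dy^2)$, a combination of the limits is
$\xi=dh$ with $h$ harmonic. Separation of variables and $\xi\in L^2$ give
$$h={\rm const}+\sum_{k>0}yK_1(ky)p_k(x),$$
where $K_j$ are the Bessel functions and $p_k$ is a trigonometric polynomial
with frequencies of length $k$. If $\xi\ne0$, some $p_k$ is nonzero by
analyticity. Let $(k,p)$ and $(k',p')$ be the first nonzero terms for two nonzero
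forms $\xi,\xi'$. Since $(yK_1(ky))'=-kyK_0(ky)$,
$$\frac{\langle\xi,\xi'\rangle}{y^4K_1(ky)K_1(k'y)}
=kk'\frac{K_0(ky)K_0(k'y)}{K_1(ky)K_1(k'y)}\,pp'+\nabla p\cdot\nabla p'
+O(e^{-\epsilon y}).$$
Now $K_0(y)/K_1(y)=1-1/(2y)+O(y^{-2})$ and $pp'\not\equiv0$. The coefficient of
$1/y$ shows that $\langle\xi,\xi'\rangle\not\equiv0$.

In a linear relation among the four generators of $\mathcal W$, the constant
term vanishes, by decay. A nonzero real binary quadratic form is either definite
or a product of two real linear forms, so no relation remains. Thus
$\dim\mathcal W=4$.

If $\mathcal W$ were $\Delta$-stable, a nonzero polynomial in $\Delta$ would
annihilate $|\xi|^2$. The mean of $|\xi|^2$ over $x$ would then be a nonzero
solution of an Euler equation in $y$. Such a solution cannot decay
exponentially.
\end{proof}

We fix such a manifold. For $\lambda\ge0$ and $\tau>0$, $\tau\neq1$, set
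\begin{equation}
Q_\tau(\lambda)=\prod_{n\ge0}
\Big(1+\frac{\lambda}{4(\tau+n)(\tau+n-1)}\Big).
\end{equation}
The function
\begin{equation}\label{psi}
\psi(\lambda)=\frac4\lambda+\partial_\tau\log Q_\tau(\lambda)\big|_{\tau=2}
=\frac4\lambda-\sum_{n\ge2}\frac{(2n-1)\lambda}{n(n-1)(4n(n-1)+\lambda)}
\end{equation}
is strictly decreasing for $\lambda>0$. Let $\mathcal E$ be the space of finite
sums of real eigenfunctions of $\Delta$ with positive eigenvalues. We define
linear functionals on $\mathcal E$ by putting, when $\Delta a=\lambda a$,
\begin{equation}\label{eL}
e_{\xi\xi'}(a)=\frac\lambda4Q_2(\lambda)\av\big(a\langle\xi,\xi'\rangle\big),
\qquad L_\xi(a)=\psi(\lambda)\,e_{\xi\xi}(a).
\end{equation}

\begin{cor}\label{four}
There are harmonic forms $\xi_0,\xi_1$, with
$\av\langle\xi_j,\xi_k\rangle=2\delta_{jk}$ and $[\xi_0]$ proportional to a
rational class, such that $e_{00},e_{01},e_{11},L$ are linearly independent.
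Here $e_{jk}=e_{\xi_j\xi_k}$ and $L=L_{\xi_0}$.
\end{cor}

\begin{proof}
Since $\dim\mathcal W=4$, the $e_{\xi\xi'}$ span a space $\mathcal W_0$ of
dimension three. Suppose that $L_\xi\in\mathcal W_0$ for three pairwise
non-proportional $\xi$. The corresponding $e_{\xi\xi}$ span $\mathcal W_0$, so
$\mathcal W_0$ is stable under $\psi(\Delta)$ and is annihilated by a polynomial
in it. As $\psi$ is injective, only finitely many $\lambda$ contribute to
$\mathcal W_0$, and on these $\Delta$ is a polynomial in $\psi(\Delta)$. Then
$\mathcal W_0$ is $\Delta$-stable, and so is $\mathcal W$, a contradiction. Hence
all but at most two directions will do for $\xi_0$.
\end{proof}

Let $\mathcal A\subset\mathcal E$ be a four dimensional subspace on which these
functionals are coordinates.

\subsection{Pollicott-Ruelle resonances near zero}

Let $M$ be the unit tangent bundle of $g$, with contact form $\alpha$, geodesic
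field $X$ and involution $J(x,v)=(x,-v)$. For small $a\in\mathcal A$, the
geodesic flow of $e^{2a}g$ is conjugate to the flow of the Reeb field $X_a$ of
$\alpha_a=e^a\alpha$.

For real $t$, let $d_t=d+it\xi_0$, with holonomy $\chi_t$. It is gauge equivalent
to the connection of Proposition \ref{model} with $N=1$, $A=0$ and parameter
$i\sqrt2\,t$. So for small $t\ne0$, $\chi_t$ is acyclic on $\Sigma$, hence on
$M\cong\Sigma\times S^2$. Moreover, by (\ref{factor}),
\begin{equation}\label{mu}
R_{g,\chi_t}\text{ has poles at }\pm i\mu,\qquad
\mu=2\ell_1t^2+O(t^3)\in\R,
\end{equation}
since the zeros of the numerator there are real.

Let $\cL=d_t\iota_{X_a}+\iota_{X_a}d_t$ act on $k$-forms annihilated by
$\iota_{X_a}$. We identify these with forms modulo $\alpha$, a bundle which does
not depend on $a$. Generalized resonant states at $s$ are such forms, with
distributional coefficients, which are killed by a power of $\cL+s$ and have wave
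front set in the conormal bundle $E_u^*$ of the weak unstable foliation. Let
$m_k(s)$ be their dimension. Coresonant states are defined with $-X_a$, $d_{-t}$
and $E_s^*$. We recall four results.

\begin{itemize}
\item[(a)] The order of $R_{e^{2a}g,\chi_t}$ at $s$ is
$\sum_{k=0}^4(-1)^km_k(s)$ \cite{DZ,DGRS}. Powers of $d\alpha_a$ identify the
degrees $k$ and $4-k$. The pairing $\int_M\alpha_a\wedge u\wedge u_*$ puts
generalized resonant and coresonant states of degrees $k$ and $4-k$ in duality.

\item[(b)] If $C^k$ is the space of generalized resonant $k$-forms at $0$, then
$(C^\bullet\oplus\alpha_a\wedge C^{\bullet-1},d_t)$ computes
$H^\bullet(M,\chi_t)$ \cite[Theorem~2.1]{DR}.

\item[(c)] The anisotropic Sobolev spaces can be chosen independent of $(a,t)$.
The spectral projection for a disc with no resonance on its boundary is smooth in
$(a,t)$, each derivative costing finitely many Sobolev orders (\cite{B}, cf.\
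\cite[\S4.1]{CDDP}, \cite[Appendix~B]{CD}). In particular, derivatives of resonant
states can be paired with coresonant states. Away from the resonances, the zeta
function is jointly continuous in $a$ and $s$ \cite{DGRS}.

\item[(d)] At $(a,t)=(0,0)$, one has $(m_0,m_1,m_2)(0)=(1,4,6)$. Suppose that
$\int_My\,\alpha\wedge du\wedge du_*$ is a nondegenerate pairing between the
differentials of the resonant and of the coresonant $1$-forms at $0$. Then
$(m_0,m_1,m_2)(0)=(1,2,4)$ at $(\epsilon y,0)$ for small $\epsilon\ne0$
\cite[Theorems 2 and 3]{CDDP}.
\end{itemize}

Fix a closed disc about $0$ containing no other resonance at $(0,0)$. Let
$\cV^k=\cV^k(a,t)$ be the sum of the generalized resonant spaces in this disc,
and $P_k(s)=\det(s+\cL|_{\cV^k})$. Then $P_0,P_1,P_2$ have degrees $1,4,6$ and
are smooth in $(a,t)$. They are real by (a), since $u\mapsto J^*\bar u$ carries
resonant states at $s$ to coresonant states at $\bar s$. Set
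\begin{equation}
b(a,t)=\tr\cL|_{\cV^2}-\tr\cL|_{\cV^1}.
\end{equation}
On $\cV^\bullet$, write $d_t=D+\alpha_a\wedge\cL$. Then $D$ commutes with $\cL$,
and $D^2=-d\alpha_a\wedge\cL$. The next statement is proved for $b_1(\Sigma)=1$ in
\cite[\S2]{BL}, by the same argument.

\begin{prop}\label{quot}
Let $t\ne0$ be small and $P_0(0)\ne0$. Then $D:\cV^2\to\cV^3$ is onto. Hence
$P_2=P_1\cdot(s^2+bs+b')$, the last factor being $\det(s+\cL)$ on
$\cV^2\cap\ker D$. If $P_1(0)=0$, then $b'=0$.
\end{prop}

\begin{proof}
At a nonzero resonance, $D^2$ is an isomorphism from degree $1$ to degree $3$. At
zero, $C^0=C^4=0$ and the complex in (b) is exact. So for $w\in C^3$ the form
$\alpha_a\wedge w$ is exact in it. This means that
$w=\cL(d\alpha_a\wedge u)-Dv=-D(Du+v)$ with $u\in C^1$, $v\in C^2$.

If $P_1(0)=0$, take $u\in C^1\setminus\{0\}$ with $\cL u=0$. Then $Du=d_tu$ is
nonzero by exactness, and is killed by $D$ and by $\cL$.
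\end{proof}

\subsection{Resonant states of the hyperbolic metric}

In this subsection the metric is $g$, and $d_t=d+it\xi$ for any nonzero harmonic
$\xi$. We lift forms from $M$ to the frame bundle
$\pi_1(\Sigma)\backslash{\rm PSL}_2(\C)$. Its Maurer-Cartan form
$\left(\begin{smallmatrix}\theta/2&\beta\\ \gamma&-\theta/2\end{smallmatrix}\right)$
satisfies, with the wedge signs omitted,
\begin{equation}\label{MC}
d\beta=-\theta\beta,\quad d\gamma=\theta\gamma,\quad
\alpha={\rm Re}\,\theta,\quad d\alpha=-\beta\gamma-\bar\beta\bar\gamma .
\end{equation}
We normalize integration so that
$\int_M\alpha\beta\gamma\bar\beta\bar\gamma=1$. Let $H,U,V$ be the holomorphic
fields dual to $\theta,\beta,\gamma$, acting through the flat connection. They
commute with $\bar H,\bar U,\bar V$, and
$$[H,U]=U,\qquad[H,V]=-V,\qquad[U,V]=2H,\qquad X=H+\bar H.$$
The fields $V,\bar V$ are unstable, and $D$ is $d_t$ modulo $\theta,\bar\theta$.
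The lift of $J$ exchanges $\beta$ and $\gamma$ and changes the sign of $\theta$.
The Casimir operator $\Omega=H^2-H+UV$ and its conjugate act on functions on
$\Sigma$ as $-\Delta/4$.

Let $\phi$ be the ground state of $d_t^*d_t=\Delta-2it\xi^\sharp+t^2|\xi|^2$ with
$\av\phi=1$. Write its eigenvalue as $\sigma(2-\sigma)$, with $\sigma$ small. Then
$\phi=1+t^2\phi_2+O(t^3)$, where $\Delta\phi_2=\av|\xi|^2-|\xi|^2$. Thus, if
$\Delta a=\lambda a$ with $\lambda>0$,
\begin{equation}\label{phi}
\sigma=\frac{t^2}2\av|\xi|^2+O(t^3),\qquad
\av(a|\phi|^2)=-\frac{2t^2}\lambda\av(a|\xi|^2)+O(t^3).
\end{equation}

Let $t\neq0$ and $\tau\in\{\sigma,2-\sigma\}$. In a flat frame on ${\bf H}^3$, the
bounded eigenfunction $\phi$ equals $\int P(x,\zeta)^\tau T(\zeta)\,d\zeta$ for a
unique distribution $T$ on $S^2$, where $P$ is the Poisson kernel
(\cite{OS}, cf.\ \cite{DFG}). Spheres carry their probability measures. Put
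$f_\tau(x,v)=P(x,\zeta)^{\tau-2}T(\zeta)$, where $\zeta$ is the backward endpoint
of $(x,v)$. This descends to $M$, has mean $\phi$ along the fibres, and satisfies
\begin{equation}\label{first}
Vf_\tau=\bar Vf_\tau=0,\qquad Hf_\tau=\bar Hf_\tau=(1-\tau/2)f_\tau .
\end{equation}
In particular its wave front set lies in $E_u^*$. Set $f_{\tau*}=J^*\bar f_\tau$.
For $\tau=2-\sigma$ we write simply $f$ and $f_*$.

\begin{prop}\label{PS}
If $\Delta a=\lambda a$ with $\lambda\ge0$, then
\begin{align}
\av(af_\tau f_{\tau*})&=(\tau-1)Q_\tau(\lambda)\av(a|\phi|^2),\label{ps1}\\
\av(a\,Uf\,Vf_*)&=(\sigma-\lambda/4)\av(aff_*),\label{ps2}\\
\av(a\,U\bar Uf\,V\bar Vf_*)&=(\sigma-\lambda/4)^2\av(aff_*).\label{ps3}
\end{align}
\end{prop}

\begin{proof}
For integers $n\ge0$ define smooth functions on $\Sigma$ by
$$F_n(x)=\iint f_\tau(x,v)\bar f_\tau(x,v')
\Big(\frac{|v-v'|}2\Big)^{2n}dv\,dv' .$$
Then $F_0=|\phi|^2$. Write $P,P'$ for $P(x,\zeta),P(x,\zeta')$ and $w=\tau+n$. Since
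$|v-v'|^2=PP'|\zeta-\zeta'|^2$ and $dv=P^2d\zeta$, the function $F_n$ is the
integral of $(PP')^w(|\zeta-\zeta'|/2)^{2n}$ against $T\otimes\bar T$. From
$\Delta P^w=w(2-w)P^w$ and $\nabla\log P=-v$ one obtains
$$\Delta F_n=-4w(w-1)F_n+4w^2F_{n+1}.$$
Therefore
$$\av(aF_{n+1})=\frac{w-1}w\Big(1+\frac\lambda{4w(w-1)}\Big)\av(aF_n),$$
and $(n+1)\av(aF_n)$ tends to the right side of (\ref{ps1}).

We compute this limit in a second way. Let $k\in{\rm SO}(3)$ act on frames, and
let $\vartheta$ be the angle by which it moves the geodesic direction. Then
$(n+1)\av(aF_n)$ is the pairing of the distribution
$k\mapsto\av(af_\tau\cdot k^*f_{\tau*})$ with the probability density
$(n+1)\cos^{2n}(\vartheta/2)$. Near $\vartheta=0$ this distribution is a
continuous function, because $E_u^*\cap E_s^*=0$. Away from $\vartheta=0$ the
densities tend to zero with all derivatives. So the limit is
$\av(af_\tau f_{\tau*})$.

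Next, $Vf=0$, $H(ff_*)=0$ and $UVf_*=2Hf_*=-\sigma f_*$. Hence
$Uf\,Vf_*=(\Omega+\sigma)(ff_*)$. The same computation with the conjugate fields
gives $U\bar Uf\,V\bar Vf_*=(\bar\Omega+\sigma)(Uf\,Vf_*)$. Integration by parts
against $a$ yields (\ref{ps2}) and (\ref{ps3}).
\end{proof}

\begin{Rem}
Relations of the kind (\ref{ps1}) go back to Anantharaman-Zelditch \cite{AZ} for
surfaces. The case $a=1$ is the pairing formula of \cite{DFG}. The limit $t\to0$
of (\ref{ps3}) corresponds to the main identity of \cite{CDDP}.
\end{Rem}

\subsection{Variation formulas in degrees one and two}

\begin{prop}\label{var1}
Put $\ell=2\ell_1$. For $y\in\mathcal A$, the polynomial $t^{-8}P_1(t^2z)$, taken at
$(a,t)=(t^2y,t)$, extends smoothly to $t=0$. With $e_{jk}=e_{jk}(y)$, its value
there is
\begin{equation}\label{limit}
(z+1)\left[(z^2-e_{11}z+\ell^2)(z+1-e_{00})-e_{01}^2z\right].
\end{equation}
\end{prop}

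\begin{proof}
We first construct a basis of $\cV^1(0,0)$. For each $\xi$, the state $f$ spans
$\cV^0(0,t)$ and has mean $1$. So it is smooth in $t$, and
$f=1+ith_\xi+O(t^2)$. Here $h_\xi$ is the solution of mean zero of
$Xh_\xi=-\xi(X)$ in the anisotropic space; it is real and linear in $\xi$. By
(\ref{first}), the real closed form $\xi+dh_\xi$ equals $u_\xi+\bar u_\xi$, where
$$u_\xi=\lim_{t\to0}(it)^{-1}Uf\,\beta,\qquad
\bar u_\xi=\lim_{t\to0}(it)^{-1}\bar Uf\,\bar\beta .$$
These are resonant states at $0$, and
$du_\xi=-d\bar u_\xi=\lim(it)^{-1}U\bar Uf\,\bar\beta\beta$.

Consider the bilinear forms
$$B(u,w)=\int_M\alpha\wedge d\alpha\wedge u\wedge J^*w,\qquad
B_y(u,w)=-\int_My\,\alpha\wedge du\wedge J^*dw .$$
They are symmetric, as $J$ reverses $\alpha$ and the orientation. By
(\ref{MC}), (\ref{phi}) and Proposition \ref{PS},
\begin{align*}
B(u_\xi,u_\xi)&=-\lim t^{-2}\av(Uf\,Vf_*)=-\tfrac12\av|\xi|^2,\\
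B_y(u_\xi,u_\xi)&=\lim t^{-2}\av(y\,U\bar Uf\,V\bar Vf_*)=-\tfrac12e_{\xi\xi}(y).
\end{align*}
Also $B(u_\xi,\bar u_{\xi'})=0$, because $d\alpha\wedge\beta\bar\gamma=0$. Write
$u_j=u_{\xi_j}$ and $e=(e_{jk}(y))$. By polarization, on
$(u_0,u_1,\bar u_0,\bar u_1)$,
\begin{equation}\label{BB}
B=-{\rm Id},\qquad B_y=-\frac12\begin{pmatrix}e&-e\\-e&e\end{pmatrix}.
\end{equation}
In particular these four states are a basis of $\cV^1(0,0)$.

We now vary $t$, with $a=0$ and $\xi=\xi_0$. The flow preserves the line bundles
spanned by $\beta,\bar\beta,\gamma,\bar\gamma$. So $\cV^1(0,t)$ is the sum of a
$\beta$-part and a $\bar\beta$-part, each of dimension two. In the first,
$(it)^{-1}Uf\,\beta$ is an eigenvector of $-\cL$ with eigenvalue $-\sigma$, and
it extends $u_0$. Pairing with the coresonant state
$(-it)^{-1}Vf_*\,d\alpha\wedge\gamma$ is an eigenfunctional, smooth in $t$, which
extends $B(\cdot,u_0)$. Its kernel is an invariant line which extends $\C u_1$.
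The second part is treated in the same way. By (\ref{mu}) and (a), the two
remaining eigenvalues are $\pm i\mu$. Let $K(a,t)$ be the matrix of $-\cL$ in a
smooth basis of $\cV^1(a,t)$ extending these eigenvectors. Then
\begin{equation}\label{Kt}
K(0,t)=t^2\,{\rm diag}(-1,\pm i\ell,-1,\mp i\ell)+O(t^3).
\end{equation}

Finally we vary $a$. Let $Z=\partial_\epsilon X_{\epsilon y}|_{\epsilon=0}$, so that
$\iota_Zd\alpha=dy$ modulo $\alpha$. Let $u,w\in\cV^1(0,0)$ and $w_*=J^*w$. Since
$d\alpha\wedge du=d\alpha\wedge dw_*=0$, the form $\alpha\wedge d\alpha\wedge w_*$ is
closed, and
$$B(\cL_Zu,w)=\int_M\alpha\wedge d\alpha\wedge\iota_Zdu\wedge w_*
=-\int_M\alpha\wedge dy\wedge du\wedge w_*=-B_y(u,w).$$
As $K(0,0)=0$, first order perturbation theory and (\ref{BB}) give
\begin{equation}\label{Ka}
\partial_aK(0,0)\,y=\frac12\begin{pmatrix}e&-e\\-e&e\end{pmatrix}.
\end{equation}

By (\ref{Kt}) and (\ref{Ka}), $t^{-2}K(t^2y,t)$ is smooth at $t=0$. In the basis
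$u_0+\bar u_0$, $u_1+\bar u_1$, $u_1-\bar u_1$, $u_0-\bar u_0$, its value there is
$$\begin{pmatrix}-1&0&0&0\\0&0&\pm i\ell&0\\0&\pm i\ell&e_{11}&e_{01}\\
0&0&e_{01}&e_{00}-1\end{pmatrix},$$
whose characteristic polynomial is (\ref{limit}).
\end{proof}

The vanishing of $b$ on the two axes, used below, and the resulting bound
$b=O(t^4)$ appear in \cite{BL} for $b_1(\Sigma)=1$. We need the leading
coefficient.

\begin{prop}\label{var2}
The function $t^{-4}b(t^2y,t)$ extends smoothly to $t=0$, with value $L(y)$.
\end{prop}

\begin{proof}
Fix a small $t\ne0$. At $a=0$, set
$$v_+=f_\sigma\,\beta\bar\beta,\qquad
v_-=U\bar Uf\,\beta\bar\beta-\sigma f\,(\beta\gamma-\bar\beta\bar\gamma).$$
By (\ref{MC}) and (\ref{first}) these are resonant states at $s_\pm=\pm\sigma$.
Using $VUf=\bar V\bar Uf=-\sigma f$, one checks that $Dv_\pm=0$. So by
Proposition \ref{quot}, $s_\pm$ are the two roots of $s^2+bs+b'$, and $b(0,t)=0$.

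These roots are simple. Thus they and their eigenvectors in $\ker D$ are smooth
in $a$ near $0$, and satisfy $d_tv=-se^a\alpha\wedge v$. Differentiating in the
direction $y$ gives
$$d_t\dot v+s\,\alpha\wedge\dot v=-(\dot s+sy)\,\alpha\wedge v.$$
The form $v_*=J^*\bar v$ satisfies $d_{-t}v_*=s\,\alpha\wedge v_*$, so it pairs to
zero with the left side. Hence
\begin{equation}\label{db}
\partial_ab(0,t)\,y=\sigma\,(I_+-I_-),\qquad
I_\pm=\frac{\int_My\,\alpha\wedge v_\pm\wedge v_{\pm*}}
{\int_M\alpha\wedge v_\pm\wedge v_{\pm*}} .
\end{equation}
The densities of $\alpha\wedge v_\pm\wedge v_{\pm*}$ are $f_\sigma f_{\sigma*}$ and
$U\bar Uf\,V\bar Vf_*-2\sigma^2ff_*$, and the denominators are nonzero by
Proposition \ref{PS}.

The $I_\pm$ are linear in $y$, so to evaluate them we may assume
$\Delta y=\lambda y$. Put $I=\av(y|\phi|^2)/\av|\phi|^2$. Proposition \ref{PS} gives
\begin{align*}
I_+&=Q_\sigma(\lambda)I
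=\Big(-\frac{\lambda^2}{16\sigma^2}+O(1)\Big)Q_{2+\sigma}(\lambda)I,\\
I_-&=\Big(-\frac{\lambda^2}{16\sigma^2}+\frac\lambda{2\sigma}+1\Big)
Q_{2-\sigma}(\lambda)I .
\end{align*}
By (\ref{psi}),
$\sigma(I_+-I_-)=\big(-\frac{\lambda^2}8Q_2(\lambda)\psi(\lambda)+O(\sigma)\big)I$.
Together with (\ref{eL}), (\ref{phi}) and (\ref{db}), this yields
\begin{equation}\label{db2}
\partial_ab(0,t)\,y=t^2L(y)+O(t^3).
\end{equation}

Now take $t=0$ and $\det(e_{jk}(y))\ne0$. By (\ref{BB}), the hypothesis of (d)
holds. So at $(\epsilon y,0)$ there are exactly two nonzero resonances in the disc,
with multiplicity, in each of the degrees $1$ and $2$. They coincide, since $D$ is
injective on the corresponding states of degree $1$. Thus $b(\epsilon y,0)=0$ for
small $\epsilon$. Such $y$ are dense in $\mathcal A$, so the Taylor series of
$b(\cdot,0)$ at $0$ vanishes. It follows that
$$b(a,t)=\partial_ab(0,t)\,a+O(|a|^2|t|+|a|^3).$$
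By (\ref{db2}), the smooth function $b(t^2y,t)$ equals $t^4L(y)+O(t^5)$.
\end{proof}

\subsection{Zeros, poles and values at the origin}

\begin{thm}\label{B}
Let $(\Sigma,g)$ be one of the infinitely many hyperbolic $3$-manifolds of
Proposition \ref{prod}, and $\mathcal U$ a $C^\infty$ neighborhood of $g$. There is
an acyclic character $\chi:\pi_1(\Sigma)\to U(1)$ of finite order such that each of
the following holds for some real analytic negatively curved metric
$g'\in\mathcal U$:
\begin{itemize}
\item[\rm(i)] $R_{g',\chi}$ has a simple zero at $0$;
\item[\rm(ii)] $R_{g',\chi}$ has a simple pole at $0$;
\item[\rm(iii)] $R_{g',\chi}$ has a double pole at $0$;
\item[\rm(iv)] $R_{g',\chi}$ is holomorphic at $0$, with any prescribed real value.
\end{itemize}
\end{thm}

\begin{proof}
Write $P_1=s^4+c_3s^3+c_2s^2+c_1s+c_0$. By Propositions \ref{var1} and \ref{var2},
$$\Phi_t(y)=\big(t^{-8}c_0,\ t^{-6}c_1,\ t^{-4}c_2,\ t^{-4}b\big)(t^2y,t)\in\R^4$$
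is smooth in $(y,t)$, including at $t=0$. By Corollary \ref{four}, there is
$y_0\in\mathcal A$ with
$$e_{00}=1,\qquad e_{01}=\ell,\qquad e_{11}=0,\qquad L=0 .$$
At $y_0$ the polynomial (\ref{limit}) is $(z+1)z^3$, so $\Phi_0(y_0)=0$. The three
lower coefficients of the cubic factor in (\ref{limit}) are
$$\ell^2(1-e_{00}),\qquad\ell^2-e_{01}^2-e_{11}(1-e_{00}),\qquad1-e_{00}-e_{11}.$$
Since $\ell\neq0$, the map $\Phi_0$ is a local diffeomorphism at $y_0$.

Hence for each small $t\ne0$ there is a point $a_t=t^2(y_0+O(t))$ of $\mathcal A$ at
which $c_0,c_1,c_2,b$ vanish and form a system of local coordinates. At $a_t$,
both $c_3$ and $P_0(0)$ equal $t^2+O(t^3)$, so they are nonzero. For $P_0(0)$ this
holds because it is $0$ when $t=0$ and $\sigma$ when $a=0$. We fix a small $t\ne0$
with $t[\xi_0]\in2\pi H^1(\Sigma,{\bf Q})$ and put $\chi=\chi_t$. For $a$ near $a_t$,
the metric $g'=e^{2a}g$ is analytic, negatively curved, and in $\mathcal U$.

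By (a), $R_{g',\chi}P_1^2/(P_0^2P_2)$ is holomorphic and nowhere zero in the disc.
It is continuous in $a$ by (c) and Cauchy's formula. It is real for real $s$, as
each geodesic occurs with both orientations. So on the hypersurface $c_0=0$,
Proposition \ref{quot} gives
\begin{equation}\label{final}
R_{g',\chi}(s)=W_a(s)\,\frac{b+s}{c_1+c_2s+c_3s^2+s^3},
\end{equation}
where $W_a$ is holomorphic and $W_a(0)$ is real, nonzero and continuous in $a$.

We obtain (i) by taking $b=0$, $c_1\ne0$; (ii) by taking $c_1=0$, $bc_2\ne0$; and
(iii) by taking $c_1=c_2=0$, $b\neq0$. On a small half circle
$b^2+c_1^2=\epsilon^2$, $c_1>0$, $c_2=0$, the value $W_a(0)b/c_1$ runs through all of
$\R$. This gives (iv).
\end{proof}

Taking direct sums of copies of $\chi$, we obtain the following.

\begin{cor}
Every integer is the order at zero of the Ruelle zeta function of an acyclic
unitary representation, for some analytic negatively curved metric on $\Sigma$.
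\end{cor}

\begin{Rem}
The alternative left open in \cite{BL} is whether $b$ vanishes when a resonance of
degree one crosses zero. By (\ref{final}), both cases occur on our manifolds. The
metrics we obtain lie on a hypersurface of $\mathcal A$, so they say nothing against
Fried's formula for generic metrics. Nor do they conflict with the dynamical
torsion of Chaubet-Dang \cite{CD}, which corrects the leading coefficient by the
torsion of the complex in (b). We do not know whether Theorems \ref{A} and \ref{B}
have analogues on every closed hyperbolic $3$-manifold, or in higher dimensions.
\end{Rem}

\end{document}
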